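\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}

\setlength\parskip{0.5em plus 0.1em minus 0.2em}

\title{Equivariant Seiberg--Witten theory and diffeomorphisms of $\CP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We disprove the analogue of the Smale conjecture for the complex projective plane. The diffeomorphism group of $\CP^2$ is not homotopy equivalent to the isometry group of the Fubini--Study metric, nor to any finite-dimensional complex. It follows that the space of symplectic forms on $\CP^2$ has infinitely many non-zero homotopy groups, and that some smooth $\CP^2$-bundle over a simply connected base has no fibrewise symplectic form. We also prove that the space of positive scalar curvature metrics has non-zero homotopy and homology in infinitely many degrees for $\#^a (S^2 \times S^2)$ and for $\#^p \CP^2 \#^q \CPb^2$, $p \neq q$. The proofs use localisation in equivariant $KO$-theory to extract Miyazawa's degree of an involution from the families associated to it.
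\end{abstract}

\maketitle

\section{Introduction}

This paper answers the question whether the inclusion
\begin{equation}\label{equ:smale}
PU(3) \rtimes \Z_2 \to \Diff(\CP^2)
\end{equation}
of the isometry group of the Fubini--Study metric is a homotopy equivalence. This is the analogue for $\CP^2$ of the Smale conjecture. By Gromov's theorem \cite{gro}, it amounts to asking whether the space of symplectic forms which are diffeomorphic and cohomologous to the Fubini--Study form is contractible. We show that (\ref{equ:smale}) fails to induce an isomorphism on $\pi_j$ for infinitely many $j$, and that it fails already for $j = 0$ or $j = 1$.

Our method comes from Baraglia's equivariant Seiberg--Witten theory \cite{bar}. There the equivariant monopole map of a finite group action is studied in two ways. The Borel construction relates it to the monopole maps of families \cite[\textsection 4]{bar}, and localisation in $K$-theory relates it to the count of invariant solutions \cite[\textsection 6.2]{bar}. We combine the two for an involution which acts antilinearly on spinors. The count of invariant solutions is then Miyazawa's degree \cite{miy}. If the Borel family over $\RP^n$ has a fibrewise metric of positive scalar curvature, we find that this degree is congruent to $\pm 1$ modulo a power of $2$ which grows with $n$. On the other hand, we construct involutions of degree greater than $1$ whose Borel families are standard over any prescribed skeleton of $\RP^\infty$.

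\subsection{Earlier work}

The diffeomorphism groups of $S^2$ and $S^3$ retract onto their isometry groups \cite{sma,hat}, as do those of all spherical space forms of dimension $3$ \cite{bk}. Watanabe \cite{wat} proved that this is false for $S^4$. Lin and Xie conjecture that Watanabe's bundles stay non-trivial in every oriented $4$-manifold, and point out that the propagator needed to detect them is obstructed on $\CP^2$ \cite[Conjecture 1.13, Remark 1.14]{lx}. Rational tautological classes do not distinguish the two sides of (\ref{equ:smale}) \cite{bar2}. To our knowledge no difference between them was known. See \cite{sal} for the symplectic side of the problem.

The closest earlier work is that of Kang, Park and Taniguchi \cite{kpt}, and the idea of comparing Miyazawa's degree with a families invariant is theirs. Using the $Pin(2)$-symmetry of a spin mapping torus, they prove that an involution of $S^4$ of degree $3$ is an exotic diffeomorphism. They also prove that the space of positive scalar curvature metrics on $S^4$ is disconnected and has infinitely many non-zero homotopy groups \cite[Theorems 1.1, 1.4]{kpt}. Their invariant of diffeomorphisms is not defined for $\CP^2$, which is not spin, and they ask whether $\CP^2$ has an exotic diffeomorphism \cite[Question 1.8]{kpt}. Their involution is an input to our construction.

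For spin manifolds of dimension at least $6$, the space of positive scalar curvature metrics is either empty or has infinitely many non-zero homotopy groups \cite{berw}. In dimension $4$, non-trivial classes were found in \cite{rub,kon,ar}. These results concern indefinite manifolds with fairly large $b_2$, and for a fixed manifold they give classes in a bounded range of degrees.

\subsection{Main results}

We write $\Diff_0(X)$ for the identity component of $\Diff(X)$ and $\mathcal{R}^+(X)$ for the space of metrics of positive scalar curvature on $X$. All such spaces have the $C^\infty$-topology.

\noindent {\bf Diffeomorphisms of $\CP^2$.}

\begin{theorem}\label{thm:cp2}
The following hold.
\begin{itemize}
\item[(1)]{$H_j( \Diff_0(\CP^2) ; \Z_2) \neq 0$ for infinitely many $j$. In particular $\Diff(\CP^2)$ is not homotopy equivalent to a finite-dimensional complex.}
\item[(2)]{For every $N \ge 1$ there is a $j$ with $N \le j \le 2N+3$ such that $\pi_j( \Diff_0(\CP^2) , PU(3) ) \neq 0$. For $N = 1$ one can take $j \le 3$.}
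\item[(3)]{Either some diffeomorphism of $\CP^2$ supported in a ball is not smoothly isotopic to the identity, or $\pi_1( \Diff_0(\CP^2))$ surjects onto $\Z_2$.}
\end{itemize}
\end{theorem}

Since $\pi_1(PU(3)) \cong \Z_3$, each of the three statements implies that (\ref{equ:smale}) is not a homotopy equivalence. We do not determine which alternative in (3) holds, so the existence of an exotic diffeomorphism of $\CP^2$ remains open.

\noindent {\bf Symplectic forms.} Let $\mathcal{S}$ be the space of symplectic forms on $\CP^2$ cohomologous to the Fubini--Study form $\omega$, and let $\mathcal{S}_0$ be the component of $\omega$.

\begin{corollary}\label{cor:symp}
The homotopy groups and the mod $2$ homology groups of $\mathcal{S}_0$ are non-zero in infinitely many degrees. Either $\mathcal{S}$ is disconnected or $H_1(\mathcal{S} ; \Z_2) \neq 0$.
\end{corollary}

\begin{corollary}\label{cor:bundle}
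There is a smooth $\CP^2$-bundle over a simply connected finite complex whose structure group does not reduce to any compact Lie subgroup of $\Diff(\CP^2)$. This bundle has no fibrewise symplectic form.
\end{corollary}

\noindent {\bf Positive scalar curvature.}

\begin{theorem}\label{thm:psc}
Let $X$ be $\#^a (S^2 \times S^2)$ with $a \ge 0$, or $\#^p \CP^2 \#^q \CPb^2$ with $p \neq q$.
\begin{itemize}
\item[(1)]{Some component of $\mathcal{R}^+(X)$ has non-zero homotopy groups in infinitely many degrees and non-zero mod $2$ homology groups in infinitely many degrees.}
\item[(2)]{No non-empty $\Diff(X)$-invariant subspace $\mathcal{R} \subseteq \mathcal{R}^+(X)$ has the mod $2$ homology of a point. If $X$ is definite, then $\mathcal{R}$ is not path-connected or $H_1(\mathcal{R} ; \Z_2) \neq 0$.}
\end{itemize}
\end{theorem}

For $X = S^4$, the statement on homotopy groups and part (2) follow from \cite{kpt}.

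\noindent {\bf A constraint on equivariant families of metrics.} The gauge theory enters through the following theorem. Admissible triples $(X,\tau,\s)$ and their degrees are defined in Section \ref{sec:mm}. The main example is $\CPb^2$ with an involution $\tau$ which acts as $-1$ on $H^2$ and fixes a surface.

\begin{theorem}\label{thm:constraint}
Let $(X,\tau,\s)$ be an admissible triple of degree $m$ and set $r = \lceil b_+(X)/8 \rceil$. Let $B$ be a finite free $\Z_2$-complex and let $\lambda$ be the associated real line bundle on $B/\Z_2$. Suppose that there is an equivariant map $B \to \mathcal{R}^+(X)$, where $\Z_2$ acts on metrics by $\tau^*$.
\begin{itemize}
\item[(1)]{We have $2^{12r-1}(m^2-1)(1-\lambda) = 0$ in $KO(B/\Z_2)$.}
\item[(2)]{If $b_+(X) = 0$, then $m$ is odd and $1 + \frac{m-1}{2}(1-\lambda) \in KO(B/\Z_2)$ is the class of a real line bundle.}
\end{itemize}
\end{theorem}

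\subsection{Structure of the paper}

Section \ref{sec:mm} sets up the $O(2)$-equivariant monopole map of a family of metrics and its degree in $KO$-theory. In Section \ref{sec:loc} we compute this degree in two ways, by localisation (\textsection \ref{sec:locko}) and from positive scalar curvature (\textsection \ref{sec:psc}), and deduce Theorem \ref{thm:constraint} (\textsection \ref{sec:constraint}). Section \ref{sec:sum} constructs the involutions to which we apply it. The remaining results are proven in Section \ref{sec:top}, and Section \ref{sec:ex} contains examples.

\subsection{Conventions}

We set $\Gamma = O(2) = S^1 \rtimes \langle I \rangle$, where $I$ acts on the standard representation $\C$ by conjugation. Every $\Z_2$-space is regarded as a $\Gamma$-space through $\Gamma/S^1 = \Z_2$. The real sign representation of $\Z_2$, and any line bundle associated to it, is denoted by $\lambda$. Thus $(1-\lambda)^2 = 2(1-\lambda)$. Spheres $S^n$ used as parameter spaces carry the antipodal action.

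\section{Real monopole maps in families}\label{sec:mm}

\subsection{The degree in $KO$-theory}

Let $B$ be a compact metrisable $\Z_2$-space. We consider $\Gamma$-equivariant fibrewise based maps
\[
f : S^W \to S^{W'},
\]
where $W,W'$ are real $\Gamma$-vector bundles over $B$ and $S^W$ is the fibrewise one-point compactification. {\em Stable equivalence} is the equivalence relation on such maps generated by equivariant homotopy, replacement of $W$ or $W'$ by an isomorphic bundle, and suspension by a $\Gamma$-vector bundle.

We call a $\Gamma$-vector bundle {\em spin} if its rank is divisible by $8$ and it admits a $\Gamma$-equivariant spin structure. A choice of such a structure gives a Thom class $t_W$ and a Thom isomorphism in $KO_\Gamma$ \cite{ati}. A different choice multiplies $t_W$ by a class $\epsilon L \in KO_\Gamma(B)$, where $\epsilon$ is a locally constant sign and $L$ is an equivariant real line bundle. We call the classes $\epsilon L$ {\em trivial units}. They form a group in which every element has square $1$. For any $W$, the bundle $W^{\oplus 8} = W \otimes_\R \C^4$ is spin, because it is a complex bundle with trivial determinant. For this spin structure, the complexification of the Thom class is the complex Thom class, up to sign.

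We say that $f$ is {\em spin} if there is a $\Gamma$-vector bundle $A$ such that $W \oplus A$ and $W' \oplus A$ are spin. In this case define $\delta(f) \in KO_\Gamma(B)$ by
\[
(f \wedge id_A)^*( t_{W' \oplus A} ) = \delta(f) \, t_{W \oplus A}.
\]

\begin{lemma}\label{lem:delta}
Up to multiplication by a trivial unit, $\delta(f)$ depends only on the stable equivalence class of $f$. It is compatible with pullback.
\end{lemma}
\begin{proof}
Thom classes are multiplicative, so adding a spin bundle to $A$ does not change $\delta(f)$. Given two choices $A_1,A_2$, add $W \oplus A_2$ to the first and $W \oplus A_1$ to the second. The results agree, so $\delta(f)$ is independent of $A$ up to trivial units. If $f$ is suspended by $C$, then we may use $A \oplus C^{\oplus 7}$ in place of $A$. A bundle isomorphism affects only the choice of spin structures. Homotopy invariance and compatibility with pullback are clear.
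\end{proof}

\subsection{Finite-dimensional approximation}

We recall the construction of \cite{fur,bf}. Let $\mathcal{H},\mathcal{H}'$ be Hilbert space representations of $\Gamma$. By a {\em Fredholm family} over $B$ we mean a continuous equivariant map
\[
F = \ell + c : B \times \mathcal{H} \to \mathcal{H}'
\]
with bounded zero set, where $\ell$ is an equivariant norm-continuous family of linear Fredholm operators and $c$ sends bounded sets to relatively compact sets.

Choose $R$ larger than the norm of every zero. Since $F$ is proper on closed bounded sets, there is an $\varepsilon > 0$ such that $\|F\| \ge \varepsilon$ on the sphere of radius $R$. Choose a finite-dimensional subrepresentation $W' \subset \mathcal{H}'$ which is transverse to every $\ell_x$, and such that the values of $c$ on the ball of radius $R$ lie within $\varepsilon/2$ of $W'$. Let $W = \ell^{-1}(W')$ and let $p$ be the orthogonal projection to $W'$. Then $\ell + pc : W \to W'$ has no zeros on the sphere bundle of radius $R$, so it determines a map $f : S^W \to S^{W'}$. The stable equivalence class of $f$ does not depend on the choices and is compatible with pullback. Applying this over $B \times [0,1]$ shows that homotopic Fredholm families give stably equivalent maps. If $f$ is spin we write $\delta(F) = \delta(f)$.

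\subsection{The monopole map}

For a spin$^c$-structure $\s$, we write $c(\s)$ for its Chern class and $-\s$ for its charge conjugate.

\begin{definition}
An {\em admissible triple} $(X,\tau,\s)$ consists of a closed, connected, oriented, smooth $4$-manifold $X$ with $b_1(X) = 0$, an orientation preserving smooth involution $\tau$ and a spin$^c$-structure $\s$, such that:
\begin{itemize}
\item[(1)]{the fixed point set of $\tau$ has a $2$-dimensional component,}
\item[(2)]{$\tau$ acts trivially on $H^+(X)$, the space of self-dual harmonic forms of a $\tau$-invariant metric,}
\item[(3)]{$\tau^*\s \cong -\s$ and $c(\s)^2 = \sigma(X)$.}
\end{itemize}
\end{definition}

Fix an admissible triple and a $\tau$-invariant metric $g_0$, with spinor bundles $S^\pm$. A {\em Real structure} on $\s$ is an antilinear isometric lift $I$ of $\tau$ to $S^\pm$ which is compatible with Clifford multiplication and satisfies $I^2 = 1$. The next lemma is well known, see \cite{miy,bar3}.

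\begin{lemma}
There is a Real structure on $\s$, unique up to gauge equivalence.
\end{lemma}
\begin{proof}
By (3) there is an antilinear isometric lift $I$ compatible with Clifford multiplication. Since $b_1(X) = 0$, we have $I^2 = e^{i\theta}$ for a real function $\theta$. At a point $x$ of a fixed surface with normal frame $e_3,e_4$, the lift is a unit complex multiple of $j e_3 e_4$, where $j$ is a quaternionic structure on the spinors at $x$. Hence $I^2 = 1$ at $x$, and we may take $\theta(x) = 0$. As $I$ commutes with $I^2$, we get $\tau^*\theta = -\theta$. Then $e^{-i\theta/2}I$ is a Real structure. If $I$ is a Real structure, then any other has the form $e^{i\eta}I$ with $\tau^*\eta = \eta$, and this equals $e^{i\eta/2} I e^{-i\eta/2}$.
\end{proof}

Fix $I$ and an $I$-invariant connection $A_0$ on the determinant line. For an arbitrary metric $g$, let $b_g$ be the positive $g_0$-symmetric automorphism of $TX$ such that $g(v,w) = g_0(b_g v , b_g w)$. We use $b_g$ to regard $S^\pm$ as spinor bundles for $g$ and to identify $\Lambda^+_g$ with $\Lambda^+ = \Lambda^+_{g_0}$. Let $A_g$ be the unique connection with $g$-harmonic curvature such that $A_g - A_0$ is $g$-coclosed. Set $r = \lceil b_+(X)/8 \rceil$ and
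\begin{align*}
\mathcal{H} &= L^2_4( S^+ \oplus i\Lambda^1 ), \\
\mathcal{H}' &= L^2_3( S^- \oplus i\Lambda^+ ) \oplus \big( L^2_3( i\Lambda^0 )/i\R \big) \oplus \lambda^{8r - b_+(X)}.
\end{align*}
The circle acts on spinors by scalar multiplication and trivially on forms. The element $I$ acts on spinors by the Real structure and on forms by $-\tau^*$. This makes $\mathcal{H},\mathcal{H}'$ into representations of $\Gamma$. The last summand of $\mathcal{H}'$ is included so that our maps will be spin. Define
\begin{equation}\label{equ:sw}
F_g(\psi , a) = ( D_{g,A_g + a}\psi , \; d^{+_g} a - q(\psi) , \; d^{*_g} a , \; 0 ),
\end{equation}
where $q(\psi)$ is the imaginary self-dual form acting on $S^+$ as the trace-free part of $\psi\psi^*$.

These constructions are natural, so $I F_g = F_{\tau^*g} I$. Let $\mathbf{g} = \{ g_x \}_{x \in B}$ be an {\em equivariant family of metrics}, meaning a continuous $\Z_2$-equivariant map from $B$ to the space of metrics. By the compactness theorem for the Seiberg--Witten equations, the maps $F_{g_x}$ form a Fredholm family $F_{\mathbf{g}}$ over $B$. The homotopy $(1-t)g_x + tg_0$ joins it to the constant family $F_{g_0}$. Therefore
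\begin{equation}\label{equ:const}
\text{the approximation of $F_{\mathbf{g}}$ is stably equivalent to the pullback of } f_0,
\end{equation}
where $f_0$ is the approximation of $F_{g_0}$ over a point. The same homotopy, with condition (2), shows that the bundle $iH^+_{\mathbf{g}} \to B$ of imaginary self-dual harmonic forms is equivariantly isomorphic to $\lambda^{b_+(X)}$.

\subsection{Miyazawa's degree}

The spinor spaces are sums of copies of the representation $\C$, and the Dirac operator has index $(c(\s)^2 - \sigma(X))/8 = 0$. So $f_0$ has the form
\begin{equation}\label{equ:f0}
f_0 : S^{V \oplus U} \to S^{V \oplus U \oplus \lambda^{8r}},
\end{equation}
where $V = \C^k$ and $S^1$ acts trivially on $U$. Since (\ref{equ:sw}) is linear when $\psi = 0$, we may take the restriction of $f_0$ to $S^U$ to be the inclusion. The restriction $f_0^I$ to the fixed points of $I$ is the Real Bauer--Furuta map. It is a map between spheres of the same dimension.

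\begin{definition}[\cite{miy}]
The {\em degree} of $(X,\tau,\s)$ is $m(X,\tau,\s) = | \deg( f_0^I ) |$.
\end{definition}

We use the following two results. Note that an equivariant connected sum of admissible triples, formed at points of fixed surfaces, is admissible.

\begin{theorem}[\cite{miy}, \cite{bar3}]\label{thm:mult}
The degree of an equivariant connected sum of admissible triples is the product of their degrees.
\end{theorem}

\begin{theorem}[{\cite[\textsection 1]{kpt}}]\label{thm:kpt}
There is an orientation preserving smooth involution $\iota$ of the standard $S^4$, with fixed point set a $2$-sphere, whose degree is $3$.
\end{theorem}

The first is the Real form of Bauer's connected sum formula \cite{bau}. The involution in the second is the covering transformation of the double cover branched along a Cappell--Shaneson $2$-knot.

\section{Localisation and positive scalar curvature}\label{sec:loc}

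Throughout this section $(X,\tau,\s)$ is an admissible triple of degree $m$. Set
\[
e = (1-\lambda)^{4r} \in RO(\Gamma).
\]
Up to sign this is the $KO$-theoretic Euler class of $\lambda^{8r} = \lambda \otimes \C^{4r}$. It equals $1$ if $r = 0$ and $2^{4r-1}(1-\lambda)$ if $r > 0$.

\subsection{Localisation in $KO$-theory}\label{sec:locko}

\begin{proposition}\label{prop:loc}
For any equivariant family of metrics $\mathbf{g}$, the approximation of $F_{\mathbf{g}}$ is spin. If $r = 0$ then $m$ is odd. Up to a trivial unit,
\[
\delta( F_{\mathbf{g}} ) = \begin{cases} 1 + \frac{m-1}{2}(1-\lambda) & \text{if } r = 0, \\ m e & \text{if } r > 0. \end{cases}
\]
\end{proposition}
\begin{proof}
By (\ref{equ:const}) and Lemma \ref{lem:delta}, it is enough to treat $f_0$. Suspend (\ref{equ:f0}) by seven copies of $V \oplus U$. We obtain a map $f : S^E \to S^{E'}$, where
\[
E = (V \oplus U) \otimes_\R \C^4, \qquad E' = E \oplus (\lambda \otimes \C^{4r}).
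\]
Both representations are spin. Let $\delta = \delta(f) \in RO(\Gamma)$. Since $RO(\Gamma) \to R(\Gamma)$ is injective, $\delta$ is determined by its character $\chi$, and we may compute with complex Thom classes.

For $\gamma \in \Gamma$, let $E_\gamma$ be the orthogonal complement of the fixed subspace $E^\gamma$. Restricting the equation $f^*(t_{E'}) = \delta \, t_E$ to the fixed points of $\gamma$ gives the character formula \cite[\textsection 9.7]{die}
\[
\chi(\gamma) \det( 1 - \gamma \, | \, E_\gamma ) = \deg( f^\gamma ) \det( 1 - \gamma \, | \, E'_\gamma ),
\]
where $\deg(f^\gamma)$ is taken to be zero if $\dim E^\gamma \neq \dim (E')^\gamma$.

If $\gamma \in S^1 \setminus \{1\}$, then $E_\gamma = E'_\gamma$ and $f^\gamma$ is a linear inclusion of codimension $8r$. So on $S^1$ we have $\chi = 1$ if $r = 0$ and $\chi = 0$ if $r > 0$. Every element outside $S^1$ is conjugate to $I$. We have $E^I = (E')^I$ and $\deg(f^I) = \epsilon m$ for a sign $\epsilon$, so $\chi(I) = 2^{4r} \epsilon m$. It follows that $\delta = \epsilon m e$ if $r > 0$, and that
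\[
\delta = 1 + \tfrac{\epsilon m-1}{2}(1-\lambda)
\]
if $r = 0$. In the latter case integrality forces $m$ to be odd. In both cases, multiplication by $\lambda$ reverses the sign $\epsilon$.
\end{proof}

\subsection{Positive scalar curvature}\label{sec:psc}

For a metric $g$, let $s_g$ be the scalar curvature and let $\kappa_g \in iH^+_g$ be the self-dual part of the curvature of $A_g$. We write $|\kappa_g|$ for the pointwise operator norm of its action on $S^+$.

\begin{proposition}\label{prop:linear}
Let $\mathbf{g}$ be an equivariant family of metrics, each of which satisfies $s_g > 0$ and $|\kappa_g| \le s_g/4$ everywhere on $X$. Then the approximation of $F_{\mathbf{g}}$ is stably equivalent to the inclusion $S^0 \to S^{\lambda^{8r}}$. In particular $\delta(F_{\mathbf{g}}) = e$ up to a trivial unit.
\end{proposition}
\begin{proof}
For $t \in [0,1]$ set
\[
F^t_g(\psi,a) = ( D_{g,A_g + ta}\psi , \; d^{+_g} a - t q(\psi) , \; d^{*_g} a , \; 0).
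\]
At a zero of $F^t_g$, the self-dual curvature of $A_g + ta$ is $\kappa_g + t^2 q(\psi)$. The Weitzenb\"ock formula gives
\[
0 = \int_X |\nabla \psi|^2 + \frac{s_g}{4}|\psi|^2 + \frac{1}{2}\langle \kappa_g \cdot \psi , \psi \rangle + \frac{t^2}{4}|\psi|^4 \ge \int_X \frac{s_g}{8}|\psi|^2.
\]
Hence $\psi = 0$, and then $a = 0$ because $b_1(X) = 0$. So $F^t_{\mathbf{g}}$ is a homotopy of Fredholm families from $F_{\mathbf{g}}$ to a family $F^0_{\mathbf{g}}$ of injective linear operators. The Dirac operators in $F^0_{\mathbf{g}}$ have index zero and are therefore invertible. The cokernel of $F^0_{\mathbf{g}}$ is thus $iH^+_{\mathbf{g}} \oplus \lambda^{8r-b_+(X)} \cong \lambda^{8r}$.
\end{proof}

\begin{corollary}\label{cor:one}
If $X$ has a $\tau$-invariant metric $g$ of positive scalar curvature, then $m = 1$.
\end{corollary}
\begin{proof}
The form $\kappa_g$ is an $I$-invariant element of $iH^+_g \cong \lambda^{b_+(X)}$, so it vanishes. Apply Proposition \ref{prop:linear} over a point and restrict to the fixed points of $I$.
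\end{proof}

\subsection{The constraint}\label{sec:constraint}

\begin{proof}[Proof of Theorem \ref{thm:constraint}]
The ring homomorphism $KO(B/\Z_2) = KO_{\Z_2}(B) \to KO_\Gamma(B)$ is injective, since taking $S^1$-invariant subbundles gives a left inverse. Its image contains the trivial units, because $S^1$ must act trivially on a real line bundle over $B$. So we may work in $KO_\Gamma(B)$. Let $\mathbf{g}$ be the given family of metrics.

Suppose that $b_+(X) = 0$. Then $\kappa_g = 0$ for every $g$. By Propositions \ref{prop:loc} and \ref{prop:linear}, the class $1 + \frac{m-1}{2}(1-\lambda)$ is a trivial unit. It has rank $1$, which proves (2). Its square is $1 + \frac{m^2-1}{2}(1-\lambda)$ and must equal $1$, which proves (1) for $r = 0$.

Now suppose that $r > 0$. Let $B_0$ be the closed invariant set of $x \in B$ such that $|\kappa_{g_x}| \le s_{g_x}/4$ everywhere on $X$, and let $B_1$ be the closure of its complement. The two propositions show that $me$ and $e$ agree over $B_0$ up to a trivial unit. Hence $(m^2-1)e^2$ restricts to zero on $B_0$.

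The map $x \mapsto \kappa_{g_x}$ is an equivariant section of $iH^+_{\mathbf{g}} \subseteq \lambda^{8r}$. Its zeros lie in the interior of $B_0$, so the Euler class $e$ restricts to zero on $B_1$. As $B = B_0 \cup B_1$, the product $(m^2-1)e^3$ vanishes on $B$. Finally $e^3 = 2^{12r-1}(1-\lambda)$.
\end{proof}

We draw two consequences. Let $\phi(n)$ be the number of integers $k$ with $0 < k \le n$ and $k \equiv 0,1,2$ or $4 \pmod 8$. Then $\phi(2) = 2$, $\phi(4) = 3$ and $\phi(2k) \ge k$ for all $k$. The order of $1-\lambda$ in $KO(\RP^n)$ is $2^{\phi(n)}$ \cite[Theorem 7.4]{ada}.

\begin{corollary}\label{cor:sphere}
Suppose that there is an equivariant map $S^n \to \mathcal{R}^+(X)$, where $n \ge 1$. Then $2^{\phi(n)}$ divides $2^{12r-1}(m^2-1)$. If $b_+(X) = 0$, then
\[
m \equiv \pm 1 \pmod{2^{\phi(n)+1}}.
\]
\end{corollary}
\begin{proof}
The first claim is Theorem \ref{thm:constraint} (1). The only real line bundles on $\RP^n$ are $1$ and $\lambda$, so part (2) gives $\frac{m-1}{2} \equiv 0$ or $-1$ modulo $2^{\phi(n)}$.
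\end{proof}

For a $\Z_2$-space $Y$, let $u \in H^1_{\Z_2}(Y ; \Z_2)$ be the pullback of the generator of $H^1(B\Z_2 ; \Z_2)$.

\begin{corollary}\label{cor:nilp}
Let $Y$ be a $\Z_2$-space with an equivariant map to $\mathcal{R}^+(X)$. If $m \neq 1$, then $u$ is nilpotent. If $b_+(X) = 0$ and $m = 3$, then $u^2 = 0$.
\end{corollary}
\begin{proof}
A mod $2$ cohomology class of the Borel construction of $Y$ vanishes if its pullback to every finite complex vanishes. A map from a finite complex to the Borel construction determines a double cover $B$ of that complex and an equivariant map $B \to Y$. So it suffices to prove the claims on $B/\Z_2$, with an exponent independent of $B$.

Let $M = 2^{12r-1}|m^2-1|$, a positive integer. By Theorem \ref{thm:constraint} (1), the bundle $\lambda^{\oplus M}$ is stably trivial. Its top Stiefel--Whitney class $u^M$ is therefore zero. If $b_+(X) = 0$ and $m = 3$, then part (2) says that $L \oplus \lambda$ is stably trivial for some line bundle $L$. Then $w_1(L) = u$ and $u^2 = w_2(L \oplus \lambda) = 0$.
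\end{proof}

\section{Connected sums of involutions}\label{sec:sum}

In this section we attach $2^N$ copies of $(S^4,\iota)$ to a given involution. This multiplies the degree by $3^{2^N}$, but we will see that it does not change the Borel family over $\RP^N$.

\subsection{Involutions of $\R^4$}

Let $\rho = \mathrm{diag}(1,1,-1,-1)$, acting on $S^4 = \R^4 \cup \{\infty\}$. The involution $\iota$ of Theorem \ref{thm:kpt} is linear near a fixed point. So there is an equivariant embedding of the disc $\{ |x| \ge 1/2 \} \cup \{\infty\}$, with the involution $\rho$, into $(S^4,\iota)$. We can make it orientation preserving by composing with the reflection in the first coordinate. By the disc theorem it extends to a diffeomorphism of $S^4$. After conjugating $\iota$ by this diffeomorphism, we have $\iota = \rho$ on $\{|x| \ge 1/2\}$.

Let $\mathcal{D}$ be the group of diffeomorphisms of $\R^4$ which are the identity outside the unit ball, and let $\mathcal{D}_0$ be its identity component. Set $a_\pm(x) = (x \pm 2e_1)/4$. These maps commute with $\rho$ and send the unit ball to disjoint balls inside it. For $f \in \mathcal{D}$ define
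\[
\overline{f} = \rho f \rho, \qquad \Delta(f) = (a_+ f a_+^{-1})(a_- f a_-^{-1}).
\]
These are commuting endomorphisms of $\mathcal{D}$. Conjugation by each of $\rho, a_+, a_-$ is homotopic to the identity through endomorphisms: use a path in $SO(4)$ for $\rho$ and straight line paths for $a_\pm$. Hence $f \mapsto \overline{f}$ induces the identity on every $\pi_j(\mathcal{D})$. Similarly $\Delta$ induces squaring on $\pi_0(\mathcal{D})$ and multiplication by $2$ on $\pi_j(\mathcal{D})$ for $j \ge 1$.

Set $h_0 = \iota\rho \in \mathcal{D}$ and $h_N = \Delta^N(h_0)$. Since $\iota^2 = 1$ we have $h_0 \overline{h_0} = 1$, and so $h_N \overline{h_N} = 1$. Thus $h_N\rho$ is an involution. It agrees with $\rho$ outside $2^N$ disjoint balls centred on the fixed plane, and on each of these it is a copy of $\iota$.

\begin{lemma}\label{lem:double}
For every $N \ge 0$ there is a continuous map $\gamma_N : S^N \to \mathcal{D}$, sending the base point $x_0$ to the identity, such that
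\begin{equation}\label{equ:gamma}
\gamma_N(-x) = h_N \overline{\gamma_N(x)} \quad \text{for all } x \in S^N.
\end{equation}
\end{lemma}
\begin{proof}
Set $\gamma_0(x_0) = 1$ and $\gamma_0(-x_0) = h_0$. Suppose that $\gamma_N$ is given. It suffices to find a null-homotopic based map $v : S^N \to \mathcal{D}$ such that $v(-x) = h_{N+1}\overline{v(x)}$. For then we can extend $v$ over the upper hemisphere of $S^{N+1}$, and use this relation to extend it over the lower hemisphere. The map $\Delta\gamma_N$ satisfies the relation.

If $N = 0$, then $[h_1] = [h_0]^2 = [h_0 \overline{h_0}] = 1$ in $\pi_0(\mathcal{D})$. So we may take $v = \Delta\gamma_0$.

Let $N \ge 1$. Then $\gamma_N$ takes values in $\mathcal{D}_0$, where free and based homotopy classes agree. Let $\alpha = [\gamma_N] \in \pi_N(\mathcal{D}_0)$, so that $[\Delta\gamma_N] = 2\alpha$. Since $h_N = \gamma_N(-x_0)$ lies in $\mathcal{D}_0$, Equation (\ref{equ:gamma}) gives $(-1)^{N+1}\alpha = \alpha$. If $N$ is even, then $2\alpha = 0$ and we again take $v = \Delta\gamma_N$.

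If $N$ is odd, choose a small disc $Q \subset S^N$ disjoint from $-Q$ and from $\pm x_0$. Define $w : S^N \to \mathcal{D}_0$ to be the identity outside $Q \cup -Q$, to represent $-\alpha$ on $(Q,\partial Q)$, and to satisfy $w(-x) = \overline{w(x)}$. The antipodal map preserves orientation, so $[w] = -2\alpha$. The pointwise product $v = (\Delta\gamma_N) w$ is null-homotopic and satisfies the required relation.
\end{proof}

\subsection{Involutions of $X$}

Let $(X,\tau,\s)$ be admissible. Choose an orientation preserving equivariant embedding $(\R^4,\rho) \to (X,\tau)$, and use it to regard $\mathcal{D}$ as a subgroup of $\Diff(X)$. For $N \ge 0$ set
\[
\tau_N = h_N \tau.
\]

\begin{proposition}\label{prop:tauN}
The triple $(X,\tau_N,\s)$ is admissible and has degree $3^{2^N} m(X,\tau,\s)$. For $N \ge 1$, we have $h_N \in \Diff_0(X)$ and there is a map $\gamma_N : S^N \to \Diff_0(X)$ such that $\gamma_N(-x) = \tau_N \gamma_N(x) \tau$.
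\end{proposition}
\begin{proof}
By construction $(X,\tau_N)$ is an equivariant connected sum of $(X,\tau)$ with $2^N$ copies of $(S^4,\iota)$. The first statement follows from Theorems \ref{thm:mult} and \ref{thm:kpt}. The second is Lemma \ref{lem:double}, since $h_N \overline{f} = \tau_N f \tau$ for all $f \in \mathcal{D}$.
\end{proof}

\section{Diffeomorphism groups and spaces of metrics}\label{sec:top}

\subsection{A general non-vanishing theorem}

\begin{theorem}\label{thm:general}
Let $(X,\tau,\s)$ be admissible, set $r = \lceil b_+(X)/8 \rceil$ and suppose that $g_0$ is a $\tau$-invariant metric of positive scalar curvature. Let $Y$ be one of the following spaces:
\begin{itemize}
\item[(a)]{$\Diff_0(X)$,}
\item[(b)]{$\Diff_0(X)/K$, where $K$ is the group of isometries of $g_0$ which lie in $\Diff_0(X)$,}
\item[(c)]{the path component of $g_0$ in a $\Diff(X)$-invariant subspace of $\mathcal{R}^+(X)$ containing $g_0$.}
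\end{itemize}
Then:
\begin{itemize}
\item[(1)]{$H_j(Y ; \Z_2) \neq 0$ for infinitely many $j$.}
\item[(2)]{For every $N \ge 1$, $\pi_j(Y) \neq 0$ for some $j$ with $N \le j \le 2N + 24r + 5$. If $b_+(X) = 0$ one can take $j \le 2N+3$, and $j \le 3$ when $N = 1$.}
\item[(3)]{If $b_+(X) = 0$ and $h_0 \in \Diff_0(X)$, then $H_1(Y ; \Z_2) \neq 0$.}
\end{itemize}
\end{theorem}
\begin{proof}
Let $N$ be such that $h_N \in \Diff_0(X)$. This includes all $N \ge 1$. Let $\Z_2$ act on $\Diff_0(X)$ by $f \mapsto \tau_N f \tau$ and on $\mathcal{R}^+(X)$ through $\tau_N$. The orbit map $f \mapsto f_* g_0$ is equivariant, because $\tau$ preserves $g_0$. In each of the three cases it factors as a composition of equivariant maps
\[
\Diff_0(X) \to Y \to \mathcal{R}^+(X).
\]
In case (b) this uses that $\tau$ normalises $K$. In case (c) it uses that $(\tau_N)_* g_0 = (h_N)_* g_0$ lies in $Y$, so that $\tau_N$ preserves $Y$. By Corollary \ref{cor:one} and Proposition \ref{prop:tauN}, the degree of $\tau_N$ is $m = 3^{2^N}$. For $N \ge 1$ the same proposition gives an equivariant map $S^N \to Y$.

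(1) Suppose that $H^q(Y ; \Z_2) = 0$ for all $q \ge N$, for some $N \ge 1$. Consider the spectral sequence
\begin{equation}\label{equ:ss}
E_2^{p,q} = H^p( \Z_2 ; H^q(Y ; \Z_2) ) \Longrightarrow H^{p+q}_{\Z_2}(Y ; \Z_2).
\end{equation}
By assumption $E^{p,0}_\infty = E^{p,0}_{N+1}$. In the corresponding spectral sequence for $S^N$, the first non-zero differential is $d_{N+1}$, so there $u^p$ is non-zero in $E_{N+1}^{p,0}$ for every $p$. By naturality for $S^N \to Y$, the same holds for $Y$. Thus $u$ is not nilpotent in $H^*_{\Z_2}(Y ; \Z_2)$. This contradicts Corollary \ref{cor:nilp} for $\tau_N$.

(2) If $\pi_j(Y) = 0$ for $N \le j < n$, then the equivariant map $S^N \to Y$ extends to $S^n$, one pair of hemispheres at a time. So Corollary \ref{cor:sphere} applies to $\tau_N$. The $2$-adic valuations of $m-1$ and $m+1$ are $N+2$ and $1$. Hence $\phi(n) \le N + 12r + 2$, which is false for $n = 2N + 24r + 6$. If $b_+(X) = 0$ we get $\phi(n) \le N+1$. This is false for $n = 2N+4$, and for $n = 4$ when $N = 1$.

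(3) Take $N = 0$, so that $m = 3$. By Corollary \ref{cor:nilp} we have $u^2 = 0$. Since $Y$ is path-connected, the differential $d_2 : E_2^{0,1} \to E_2^{2,0}$ in (\ref{equ:ss}) must be non-zero. Hence $H^1(Y ; \Z_2) \neq 0$.
\end{proof}

\subsection{The projective plane}

Let $X = \CPb^2$, let $\tau$ be complex conjugation and let $c(\s)$ be a generator of $H^2(X ; \Z)$. Then $\tau$ fixes $\RP^2$, $b_+(X) = 0$, $\tau^*c(\s) = -c(\s)$ and $c(\s)^2 = -1 = \sigma(X)$. So this triple is admissible. The Fubini--Study metric is $\tau$-invariant, and for this metric $K = PU(3)$. The spaces in Theorem \ref{thm:general} do not depend on the orientation of $X$.

\begin{proof}[Proof of Theorem \ref{thm:cp2}]
Parts (1) and (3) are Theorem \ref{thm:general} (1) and (3) in case (a), since $h_0$ is supported in a ball. The map $\Diff_0(\CP^2) \to \Diff_0(\CP^2)/PU(3)$ is a principal bundle, so the homotopy groups of the quotient are the relative homotopy groups. Part (2) is therefore Theorem \ref{thm:general} (2) in case (b).
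\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:symp}]
Gromov \cite{gro} proved that the inclusion of $PU(3)$ into the symplectomorphism group of $(\CP^2,\omega)$ is a homotopy equivalence. In particular this group is connected. By Moser's argument, the orbit map $\Diff_0(\CP^2) \to \mathcal{S}_0$ is a fibration with this group as fibre. So $\Diff_0(\CP^2)/PU(3) \to \mathcal{S}_0$ is a weak equivalence, and Theorem \ref{thm:general} gives the first claim.

If $\mathcal{S}$ is connected, then $h_0^*\omega \in \mathcal{S}_0$. Then $h_0$ is isotopic to a symplectomorphism, and hence to the identity. Now apply Theorem \ref{thm:general} (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bundle}]
By Theorem \ref{thm:cp2} (1), there are a finite connected complex $C$ and a based map $\beta : C \to \Diff_0(\CP^2)$ which is non-zero on $H_j( \, \cdot \, ; \Z_2)$ for some $j > 10$. Use $\beta$ as the clutching function of a bundle over the suspension of $C$. If the structure group reduced to a compact Lie subgroup $G$, then $\beta$ would be homotopic to a map into a conjugate of $G$. This is impossible, as a compact Lie group acting effectively on a connected $4$-manifold has dimension at most $10$.

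Suppose that the bundle had a fibrewise symplectic form. Rescale it so that each fibre has the volume of $\omega$. By \cite{gro,tau} each fibre is then symplectomorphic to $(\CP^2,\omega)$. Moser's argument and Gromov's theorem reduce the structure group to $PU(3)$, a contradiction.
\end{proof}

\subsection{Connected sums}

\begin{proof}[Proof of Theorem \ref{thm:psc}]
The involution $\rho$ of $S^4$ is admissible. So is the involution of $S^2 \times S^2$ which exchanges the factors, with the spin$^c$-structure given by the spin structure. Indeed it fixes the diagonal, and it preserves the sum of the two area forms, which spans $H^+$. These involutions preserve the round and product metrics. Taking equivariant connected sums with each other and with $\CPb^2$, we obtain an admissible triple on
\[
\#^a (S^2 \times S^2) \#^b \CPb^2
\]
for all $a,b \ge 0$. It has an invariant metric of positive scalar curvature, by the equivariant form of the Gromov--Lawson construction \cite{gl,bb}. For $b \ge 1$ this manifold is diffeomorphic to $\#^a \CP^2 \#^{a+b} \CPb^2$. So up to orientation we obtain every manifold in the statement. Part (1) now follows from Theorem \ref{thm:general} in case (c).

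For part (2), let $\Z_2$ act on $\mathcal{R}$ through the involution $\tau_0 = h_0\tau$, which has degree $3$. By Corollary \ref{cor:nilp}, the class $u \in H^1_{\Z_2}(\mathcal{R} ; \Z_2)$ is nilpotent. By (\ref{equ:ss}), $\mathcal{R}$ cannot have the mod $2$ homology of a point. If $X$ is definite then $a = 0$, so $u^2 = 0$. If $\mathcal{R}$ is path-connected, it follows as in Theorem \ref{thm:general} (3) that $H_1(\mathcal{R} ; \Z_2) \neq 0$.
\end{proof}

\section{Some examples}\label{sec:ex}

\begin{example}[A bundle over $\RP^2$]
Miyazawa \cite{miy} constructed an involution of degree $3$ on a homotopy $\CP^2$ which is topologically conjugate to complex conjugation. Hughes, Kim and Miller \cite{hkm} showed that the underlying manifold is diffeomorphic to $\CP^2$. Consider the smooth bundle
\[
S^2 \times_{\Z_2} \CP^2 \to \RP^2
\]
defined by this involution. As a topological bundle it is isomorphic to the one defined by complex conjugation, which carries a fibrewise Fubini--Study metric. But $3 \not\equiv \pm 1 \pmod 8$, so by Corollary \ref{cor:sphere} it has no fibrewise metric of positive scalar curvature. Its structure group therefore does not reduce to $PU(3) \rtimes \Z_2$. This proves that (\ref{equ:smale}) is not a homotopy equivalence without using Theorem \ref{thm:kpt}.
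\end{example}

\begin{example}[Stronger curvature conditions]
Theorem \ref{thm:general} (c) applies to any diffeomorphism invariant condition which implies positive scalar curvature and holds for $g_0$. For instance, the space of metrics of positive sectional curvature on $\CP^2$ has non-zero homotopy and homology in infinitely many degrees. The same is true of the spaces of metrics of positive Ricci curvature on $\CP^2$ and on $S^2 \times S^2$.
\end{example}

\begin{example}[The excluded connected sums]
Our argument does not cover $\#^p \CP^2 \#^p \CPb^2$ for $p \ge 1$, because this manifold carries no admissible triple. In an admissible triple, $c(\s)$ lies in the $(-1)$-eigenspace of $\tau$, which is negative definite. If $\sigma(X) = 0$ this forces $c(\s) = 0$, which is impossible for an odd intersection form.
\end{example}

\end{document}
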